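\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\W{{\bf WCP}}
\def\o{\omega}
\def\e{\varepsilon}
\def\p{\partial}
\def\na{\nabla}
\def\la{\langle}
\def\ra{\rangle}
\def\cD{{\cal D}}
\def\cK{{\cal K}}
\def\cM{{\cal M}}

\begin{document}
\baselineskip=15pt

\begin{center}
{\Large\bf INTERSECTING BRANES FOR THE TYPE IIA STRING AND THE ACHARYA-WITTEN CONES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
{\footnotesize The Type IIA equation is solved on $\R^6$ with a source carried by two transverse $3$-planes of multiplicities $p$ and $q$, whenever $q/p$ is close to $0$ or to $1$. The solutions lift to metrics of holonomy $G_2$ on the cones over the weighted projective spaces $\W^3_{p,p,q,q}$. For these ratios, this proves the conjecture of Acharya and Witten on the singularities which produce chiral fermions in M Theory. In particular, their cone over $\W^3_{N,N,1,1}$ exists for all large $N$. As $q/p\to0$, the smaller stack of branes converges to an explicit special Lagrangian in the geometry created by the larger one.}
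\end{abstract}

\section{Introduction}

A smooth manifold of holonomy $G_2$ gives a compactification of M Theory with neither non-abelian gauge fields nor charged matter. The former require orbifold singularities of codimension $4$, and chiral fermions require isolated conical singularities on top of these \cite{AtW,AW}. In the dual Type IIA picture, the gauge fields live on D6-branes wrapping special Lagrangians, and the chiral fermions live at the points where two stacks of branes cross. The basic local problem is thus to find the geometry created by two stacks meeting at one point.

\medskip
This geometry is governed by the Type IIA equation, in the form given by Tseng and Yau \cite{TY} and by Fei, Phong, Picard, and Zhang \cite{FPPZ}. On a symplectic $6$-manifold with form $\o$, a primitive positive $3$-form $\varphi$ determines an almost-K\"ahler metric $g_\varphi$. Put $\hat\varphi=\star\varphi$. The equation is
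\begin{equation}\label{IIA}
d\Lambda d(|\varphi|^2\hat\varphi)=\rho_A,\qquad d\varphi=0,\qquad g_\varphi>0,
\end{equation}
where $\Lambda$ is contraction with $\o$ and $\rho_A$ is the current of the branes. The Type IIA flow was introduced in \cite{FPPZ} in order to solve it, and is developed there for $\rho_A=0$. The survey \cite{P} singles out Dirac sources as a main open direction, and stresses that the position of the branes is itself an unknown.

\medskip
Away from the branes, solutions of (\ref{IIA}) are circle reductions of torsion-free $G_2$-structures \cite{AS}. Atiyah and Witten \cite{AtW} observed that the Bryant-Salamon cone over ${\bf CP}^3$ \cite{BS} reduces to $\R^6$ with two transverse branes, and this reduction was computed by Acharya, Bryant, and Salamon \cite{ABS}. Its cyclic quotients describe two stacks of equal multiplicity. In 2001, Acharya and Witten \cite{AW} conjectured that the cone over $\W^3_{p,p,q,q}$ carries a metric of holonomy $G_2$ for all $p$ and $q$. It should describe stacks of $p$ and $q$ branes, and a chiral fermion in the bifundamental representation of $SU(p)\times SU(q)$. Their basic example is $\W^3_{N,N,1,1}$. Other cones with several stacks arise from twistor spaces of self-dual Einstein orbifolds \cite{AL,BB}. As far as we know, however, the conjectured metric had not been found for any $p\neq q$.

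\medskip
The goal of this paper is to construct it when $q/p$ is close to $0$ or to $1$. There are three main difficulties:

\medskip
$\bullet$ The symmetry group $SU(2)\times U(1)$ acts on the link with cohomogeneity two. So the problem does not reduce to ordinary differential equations, as it does for the nearly K\"ahler metrics of Foscolo and Haskins \cite{FH}.

\smallskip
$\bullet$ The orbifold changes with $p$ and $q$, and has no apparent small parameter. But the equations for circle-invariant forms involve only the ratio $\e=q/p$. The value $\e=1$ corresponds to ${\bf CP}^3$. The value $\e=0$ is a singular limit, in which a Taub-NUT bubble forms along a submanifold that has to be found.

\smallskip
$\bullet$ The linearized equation is not invertible. It has a kernel coming from changes of coordinates, and an approximate kernel coming from the bubble. We compensate for the first by terms which a Bianchi identity forces to vanish in the end, and for the second by moving the brane.

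\medskip
Several ideas are borrowed. Varying the weights of a circle action is familiar from Sasakian geometry \cite{BG}. Gluing Taub-NUT spaces into a collapsing circle bundle goes back to Foscolo \cite{F} in dimension $4$. Its analogue along special Lagrangians is anticipated by Foscolo, Haskins, and Nordstr\"om \cite{FHN}, whose conically singular $G_2$ spaces (see \cite{FHN2}) are modelled on the cone over $S^3\times S^3$. Our inner ansatz is of the type used by Joyce and Karigiannis \cite{JK}, and our gauge is a homogeneous version of that of Joyce \cite[\S 10.3]{J}.

\section{Main results}

Throughout, $p\geq q\geq1$ are coprime integers and $\e=q/p$. We set
\begin{equation}\label{Cpq}
C=\big((\C^2\times\C^2)\setminus0\big)/U(1),\qquad e^{it}\cdot(z,w)=(e^{iqt}z,\,e^{-ipt}w).
\end{equation}
Conjugating $w$ shows that $C$ is the cone, without its apex, over $\Sigma=\W^3_{p,p,q,q}$. It has transverse singularities $\C^2/\Z_p$ along $z=0$ and $\C^2/\Z_q$ along $w=0$. The group $SU(2)$ acts diagonally, and the torus $T^2$ of scalar multiplications on $z$ and $w$ induces a circle action on $C$.

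\subsection{The Acharya-Witten cones}

\begin{theorem}\label{th:cone}
There is a constant $\e_0>0$ with the following property. If $q/p<\e_0$ or $q/p>1-\e_0$, then $\W^3_{p,p,q,q}$ carries a smooth nearly K\"ahler orbifold structure, invariant under $SU(2)\times U(1)$. The Riemannian cone over it has holonomy exactly $G_2$.
\end{theorem}

The theorem covers $\W^3_{N,N,1,1}$ and $\W^3_{N+1,N+1,N,N}$ for all large $N$. Multiplicities with a common factor are obtained by dividing by a finite subgroup of the circle. We do not prove the conjecture for the intermediate ratios, and our constant $\e_0$ is not explicit.

\subsection{The Type IIA equation with intersecting sources}

The Hopf maps of $z$ and $w$ identify the circle quotient of $C$ with $(\R^3\times\R^3)\setminus0$. The loci $z=0$ and $w=0$ become two transverse planes $\Pi_0$ and $\Pi_1$.

\begin{theorem}\label{th:IIA}
Let $p,q$ be as in Theorem \ref{th:cone}. On $\R^6\setminus(\Pi_0\cup\Pi_1)$ there are a symplectic form $\o$ and a closed, primitive, positive $3$-form $\varphi$, both $SO(3)$-invariant and homogeneous, such that
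\begin{equation}\label{source}
d\Lambda d(|\varphi|^2\hat\varphi)=-8\pi\,(p\,\delta_{\Pi_0}+q\,\delta_{\Pi_1})
\end{equation}
as currents on $\R^6\setminus0$, for suitable orientations of the planes.
\end{theorem}

The planes are special Lagrangian in the following sense. They are the fixed loci of the circle action on $C$, and $\o$ and $\varphi$ lift to smooth forms on $C$ which vanish there.

\subsection{The limit $q/p\to0$}

For $x,y\in\R^3$, put
\begin{equation}\label{stack}
\o_0=\sum dy_i\wedge dx_i,\qquad
\varphi_0={1\over2|x|}\,dx_{123}-\sum dx_i\wedge dy_{jk}.
\end{equation}
Here and below, $(i,j,k)$ runs over the cyclic permutations of $(1,2,3)$, and $dy_{jk}=dy_j\wedge dy_k$. This is the solution of (\ref{IIA}) for a single stack along $x=0$.

\begin{theorem}\label{th:probe}
Let $\e=q/p\to0$. There are coordinates $(x,y)$ on $\R^6$ in which the two stacks of Theorem \ref{th:IIA} lie on $\{x=0\}$ and on
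\begin{equation}\label{L}
L=\{x=4|y|\,y,\ y\neq0\},
\end{equation}
and in which $|p\,\o-\o_0|+|p\,\varphi-\varphi_0|\leq C_K\e^{3/4}$ on each compact set $K$ disjoint from the stacks. The submanifold $L$ is special Lagrangian for $(\o_0,\varphi_0)$. Around a point of $L$, the $G_2$ metrics multiplied by $\e^{-2}$ converge locally uniformly, in orbifold charts, to the product of $\R^3$ with a Taub-NUT space.
\end{theorem}

\section{The Type IIA equation as a $G_2$ equation}

\subsection{Basic identities}

We use the following standard facts \cite{B}, \cite[Chapter 10]{J}. A positive $3$-form $\Phi$ in dimension $7$ determines a metric $g_\Phi$, a $4$-form $\Theta(\Phi)=\star\Phi$, and splittings $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{14}$ and $\Lambda^3=\Lambda^3_1\oplus\Lambda^3_7\oplus\Lambda^3_{27}$. For a $3$-form $\xi$, define a function $f_\xi$ and a $1$-form $b_\xi$ by $f_\xi\Phi={7\over3}\pi_1\xi$ and $b_\xi\wedge\Phi=\star\pi_7\xi$. Then
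\begin{equation}\label{Theta}
\Theta(\Phi+\xi)=\star\Phi+\Theta'(\xi)+Q(\xi),\qquad
\Theta'(\xi)=f_\xi\star\!\Phi+2b_\xi\wedge\Phi-\star\xi,
\end{equation}
where $Q$ is smooth and vanishes to second order at $\xi=0$. For a $1$-form $\upsilon$, the $2$-form $\star(\upsilon\wedge\star\Phi)$ lies in $\Lambda^2_7$. For a $2$-form $\beta=\beta_7+\beta_{14}$,
\begin{equation}\label{alg}
\star(\beta\wedge\Phi)=2\beta_7-\beta_{14},\qquad
\beta_{14}\wedge\star\Phi=0,\qquad
\star(\upsilon\wedge\star\Phi)\wedge\star\Phi=3\star\!\upsilon.
\end{equation}
The quadratic form $\nu\mapsto\la\iota_\nu\xi,\iota_\nu\Phi\ra$ vanishes exactly when $\xi\in\Lambda^3_7$.

If $d\Phi=0$, then the Bianchi identity $\star d\Theta(\Phi)\in\Lambda^2_{14}$ holds, and $|Ric|\leq C(|\na d\Theta(\Phi)|+|d\Theta(\Phi)|^2)$. If also $d\Theta(\Phi)=0$, then $\Phi$ is parallel, or torsion-free, and the Laplacian preserves the splittings.

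\subsection{Circle reduction}

The next lemma is the reduction of \cite{AS}, written in the variables of (\ref{IIA}).

\begin{lemma}\label{lm:red}
Let $\Phi$ be torsion-free and preserved by a nowhere vanishing vector field $V$. Put $\o=\iota_V\Phi$, $\varphi=\iota_V\Theta(\Phi)$, and $A=|V|^{-2}V^\flat$. On the quotient by $V$, the form $\o$ is symplectic, $\varphi$ is closed, primitive, and positive, and $\Lambda d(|\varphi|^2\hat\varphi)=-4\,dA$.
\end{lemma}

\noindent{\it Proof.} Both forms are closed by Cartan's formula. At each point,
$$\Phi=|V|A\wedge\o_1+\hat\varphi_1,\qquad\Theta(\Phi)={1\over2}\o_1^2+|V|A\wedge\varphi_1,$$
where $(\o_1,\varphi_1)$ is an $SU(3)$-structure on $V^\perp$ with $|\varphi_1|^2=4$. Thus $\o=|V|\o_1$ and $\varphi=|V|\varphi_1$. The norm of $\varphi$ in the metric $g_\varphi$ is given by $|\varphi|^2=4/|V|$. Hence $\Phi=A\wedge\o+{1\over4}|\varphi|^2\hat\varphi$, and $d(|\varphi|^2\hat\varphi)=-4\,dA\wedge\o$. Since $\hat\varphi\wedge\o=0$, the form $dA$ is primitive, so that $\Lambda(dA\wedge\o)=dA$. Q.E.D.

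\subsection{The Gibbons-Hawking forms}

Given a coframe $(e^i,dx_i,A)$ and $h>0$, put $\o_i=A\wedge dx_i+h\,dx_{jk}$. Then
\begin{equation}\label{GH}
\Phi=e^{123}-\sum e^i\wedge\o_i,\qquad
\Theta(\Phi)={1\over6}\sum\o_i^2-\sum e^{jk}\wedge\o_i,
\end{equation}
and $g_\Phi=\sum(e^i)^2+h\,|dx|^2+h^{-1}A^2$. The reduction along the vector dual to $A$ is
\begin{equation}\label{GHred}
\o=\sum e^i\wedge dx_i,\qquad\varphi=h\,dx_{123}-\sum dx_i\wedge e^{jk}.
\end{equation}

Let $\mu:\C^2\to\R^3$ be the $SU(2)$-equivariant Hopf map with $|\mu(z)|=|z|^2/2$, and let $\theta$ be the standard connection. We choose the sign of $x=\mu(z)$ so that $d\theta=-\star_3d(1/2|x|)$. For $A=\e\theta$ and $h=c+\e/2|x|$, the $\o_i$ extend to a smooth hyperk\"ahler triple on $\C^2$. It is flat for $c=0$, and Taub-NUT for $c>0$. Note that the brane $x=0$ is a submanifold on which $\varphi$ vanishes, so it is calibrated by $\hat\varphi$. This is the phase that we mean by special Lagrangian.

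\subsection{Homogeneous forms}

Let $\R_+\times\Sigma$ have the metric $g_c=ds^2+s^2g_\Sigma$ and the Euler field $E=s\p_s$. A form $u$ has {\it weight} $w$ if ${\cal L}_Eu=wu$. We then write $u=s^{w-1}ds\wedge u'+s^wu''$, where $u'$ and $u''$ are forms on $\Sigma$. If $w\neq0$, then $u$ is closed if and only if $u''=du'/w$, that is, $u=d\iota_Eu/w$. If $u$ has degree $k$ and $w+7-2k\neq0$, an integration by parts shows that
\begin{equation}\label{cocl}
d\star_cu=0\quad\Longleftrightarrow\quad d^\dagger u''=(w+7-2k)\,u'.
\end{equation}

For $3$-forms of weight $3$, we put $\cD u=d^\dagger u''-4u'$. If $\xi$ is such a form and is closed, then
\begin{equation}\label{D}
\cD\xi={1\over3}(d^\dagger d-12)\,\xi'.
\end{equation}

\section{The approximate solutions}

There are two cases. In Case I, $\e\to0$ and we put $\eta=\e^{1/2}$. In Case II, $\e\to1$ and we put $\eta=1-\e$. Constants do not depend on $p$ and $q$. Unless stated otherwise, all forms are homogeneous and invariant under $SU(2)\times T^2$, and they are estimated where the radial coordinate $s$ is comparable to $1$. Let $\p_z,\p_w$ generate $T^2$. An invariant form on $C$ is the same as an invariant form on $\C^4\setminus0$ annihilated by $\zeta=\e\p_z-\p_w$.

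In each case we construct closed forms $\Phi$ and $\Psi$ on $C$, of weights $3$ and $4$, such that
$$R=\Theta(\Phi)-\Psi$$
is small. We also choose a positive function $s$ of weight $1$, and identify $\Sigma$ with $\{s=1\}$. We let $g_\Sigma$ be the restriction of $g_\Phi$, and put $g_c=ds^2+s^2g_\Sigma$. The difference $g_c-g_\Phi$ is controlled by $E^\flat-s\,ds$.

\subsection{Case II}

For $\e=1$, we have $C=({\bf H}^2\setminus0)/U(1)$, with $U(1)$ acting on the right. This is the Bryant-Salamon cone $C_\infty$ over ${\bf CP}^3$. Its forms $\Phi_\infty,\Psi_\infty$ and its radial function $s$ are invariant under $U(2)\subset Sp(2)$. So they lift to invariant forms on $\C^4\setminus0$.

Let $\vartheta$ be the Euclidean dual of $\zeta$, normalized by $\vartheta(\zeta)=1$. For an invariant form $S$ on $C_\infty$, the form $S^\e=S-\vartheta\wedge\iota_\zeta S$ descends to $C$, and $S^\e-S=O(\eta)$. Put
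$$\Phi={1\over3}\,d(\iota_E\Phi_\infty)^\e,\qquad\Psi={1\over4}\,d(\iota_E\Psi_\infty)^\e.$$

A fixed finite family of local transversals to the Hopf circles serves as an atlas of orbifold charts for all $\e$ near $1$. We call these the standard charts, and put $\rho=1$. In them, $\Phi-\Phi_\infty$, $\Psi-\Psi_\infty$, $R$, and $g_c-g_\Phi$ are $O(\eta)$ with all derivatives.

\subsection{Case I: the probe brane}

The rest of this section concerns Case I. The limit cone is now $C_\infty=(\R^3\times\C^2)\setminus0$, with coordinates $(y,z)$ and $s^2=|y|^2+|z|^2$. Put $x=\mu(z)$ and $h_0=1/2|x|$, and let $\theta_0$ be the Hopf connection of $z$. The flat forms $\Phi_\infty,\Psi_\infty$ are given by (\ref{GH}) with $e^i=dy_i$, $A=\theta_0$, and $h=h_0$. Their reduction to $B=\{(x,y)\neq0\}$ is (\ref{stack}).

\begin{lemma}\label{lm:probe}
The forms $\o_0$ and $\varphi_0$ restrict to zero on $L=\{x=4|y|y\}$.
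\end{lemma}

\noindent{\it Proof.} $L$ is the graph of the gradient of ${4\over3}|y|^3$, so it is Lagrangian. The matrix $S=\p x/\p y$ has eigenvalues $8|y|$, $4|y|$, $4|y|$, and $h_0=1/8|y|^2$ on $L$. So
$$\varphi_0|_L=(h_0\det S-{\rm tr}\,S)\,dy_{123}=(16|y|-16|y|)\,dy_{123}=0.\qquad{\rm Q.E.D.}$$

Give $B$ the quotient metric, and orient $L$ by $\hat\varphi_0$. Since $L\cong\R^3\setminus0$ is invariant under rotations and dilations, it has an oriented orthonormal coframe $(e^1,e^2,e^3)$ of weight $1$ which transforms as a vector under $SO(3)$. Let $\pi:U\to L$ be an invariant conical tubular neighborhood, with fibers orthogonal to $L$. We pull forms on $L$ back to $U$ without change of notation. In particular, $h_L$ and $s_L$ denote the pull-backs of $h_0|_L$ and $s|_L$.

The group $SU(3)$ is transitive on oriented orthonormal special Lagrangian frames. So there are fiber coordinates $n=(n_1,n_2,n_3)$ on $U$, equivariant and of weight $2$, such that at the points of $L$
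\begin{equation}\label{normal}
\Phi_\infty=e^{123}-\sum e^i\wedge(\theta_0\wedge dn_i+h_L\,dn_{jk}).
\end{equation}
Put $r=|n|$, and let $\hat L$ be the preimage of $L$ in $C_\infty$. The gradient of $s$ is $E/s$, which is horizontal and tangent to $\hat L$. Hence $ds=ds_L+O(r)$. Fix an invariant cut-off function $\chi$ of weight $0$, supported in $U$ and equal to $1$ near $L$.

\subsection{The orbifold and its charts}

Consider $Y_0=y-3x/4s$. For fixed $z$, the map $y\mapsto3x/4s$ is a contraction, because $|x||y|\leq s^3/4$. So $(z,Y_0)$ is a diffeomorphism from $C_\infty$ to $(\C^2\times\R^3)\setminus0$. The zero set of $Y_0$ is $\hat L$.

The trivializations of the normal bundle of $L$ given by $Y_0$ and by $n/s$ differ by a matrix commuting with the isotropy group $SO(2)$. For one choice of sign, $\pm Y_0$ and $n/s$ are therefore equivariantly isotopic. By the uniqueness of tubular neighborhoods, there is an equivariant diffeomorphism of $C_\infty$, commuting with dilations, whose composition $Y$ with $\pm Y_0$ equals $n/s$ near $\hat L$. We shrink $U$ so that this holds on $U$. Then
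$$Z=\{(y,z,w)\in C_\infty\times\C^2:\ Y(y,z)=\mu(w)\}$$
is equivariantly diffeomorphic to $\C^4\setminus0$, and we identify $C$ with the quotient of $Z$ by $\zeta$. Dilations act on $w$ with weight $1/2$.

Let $\theta_1$ be the Hopf connection of $w$, and put $F_0=d\theta_0$ and $F_1=d\theta_1$. The $1$-form
$$A=\theta_0+\e\theta_1$$
descends to $C$, and $A(E)=0$. Let $V$ be the vector field induced by $\p_z$. For an invariant form $S$ on $C_\infty\setminus\hat L$, put $S^A=S+\e\theta_1\wedge\iota_VS$. This simply replaces $\theta_0$ by $A$. It identifies invariant forms on $C_\infty\setminus\hat L$ with invariant forms on $C\setminus\{w=0\}$, and
\begin{equation}\label{dA}
d(S^A)=(dS)^A+\e F_1\wedge\iota_VS.
\end{equation}

Over $U$, put
$$h=h_L+{\e\over2r},\qquad\o_i=A\wedge dn_i+h\,dn_{jk},\qquad\Phi_{mod}=e^{123}-\sum e^i\wedge\o_i.$$
Fixing the phase of $z$ gives orbifold charts with coordinates in $L\times\C^2$, in which $\theta_0$ is a smooth $1$-form on $U$. In these charts $\Phi_{mod}$ is smooth and positive, and the fibers $\C^2$ are Taub-NUT spaces of size $\e$, up to the term $\theta_0$ in $A$.

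Let $\rho=r+\e$ over $U$, and $\rho=1$ elsewhere. We use three kinds of {\it standard charts}, each of size comparable to $\rho$:

\smallskip
(i) away from $L$, a ball in $C_\infty$, lifted to $Z$ by a local choice of $w$;

(ii) for $r\geq\e$, a ball in $U$ times an interval in the universal cover of the circle fiber;

(iii) for $r\leq2\e$, a ball in $L$ times a ball in $\C^2$.

\smallskip
\noindent These charts may wind many times around the circle, which is harmless for invariant forms. We use the flat metric in (i), and the metric of $\Phi_{mod}$ in (ii) and (iii). In (ii), $|dA|\leq C(1+\e/r^2)\leq C/\rho$. It follows that after division by $\rho^2$, these metrics have uniformly bounded geometry.

We write $u=O(k)$ if $|\na^ju|\leq C_jk\rho^{-j}$ for all $j$. A smooth form on $U$ which vanishes to order $j$ along $L$ is $O(\rho^j)$. In both Cases I and II, we fix $0<\alpha<1$ and put
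$$\|u\|=\sup\ \rho^{1/2}|u|_{C^\alpha}.$$
The supremum is over the standard charts, and the H\"older norm is the scale-invariant one. Integrals over $\Sigma$ are taken with total mass $1$. Near $L$, this measure is comparable to $h\,dn_{123}$ times the area form of $L\cap\{s=1\}$.

\subsection{The closed forms}

The $1$-form $\tilde A=(h_L/h)A$ is smooth across $w=0$, because $r\theta_1$ is smooth. It satisfies $\tilde A=O(1)$, and $\tilde A-A=O(\e/\rho)$ for $r\geq\e$. Define
$$\kappa=\e F_1+d\big(\chi(\tilde A-A)\big).$$
Where $\chi=1$, we have $\kappa=d\tilde A-F_0$. So $\kappa$ is a smooth closed $2$-form on $C$. It is pulled back from $\Sigma$, and $\kappa=O(\e/\rho^2)$. Near $L$,
\begin{equation}\label{kappa}
\kappa={h_L\over h^2}\,\big(A\wedge d_nh-h\star_3d_nh\big)+O(\e/\rho),
\end{equation}
where $d_n$ differentiates in $n$ only. The first term is anti-self-dual on the Taub-NUT fibers, and its norm is comparable to $\e/\rho^2$.

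For a smooth invariant form $S=\theta_0\wedge S_1+S_0$ on $C_\infty$ near $\hat L$, with $S_1$ and $S_0$ forms on $U$, put $\tilde S=\tilde A\wedge S_1+S_0$. This is smooth on $C$, and where $\chi=1$,
\begin{equation}\label{dtilde}
d\tilde S=\widetilde{dS}+\kappa\wedge S_1.
\end{equation}

\begin{lemma}\label{lm:approx}
For small $\e$, there are closed forms $\Phi,\Psi$ on $C$, of weights $3$ and $4$, with $\Phi$ positive, such that

{\rm (a)} $\Phi=\Phi_{mod}+O(\rho)$ and $\Psi=\Theta(\Phi_{mod})+O(\rho)$ over $U$;

{\rm (b)} $\Phi=\Phi_\infty^A+O(\e/\rho)$ and $\Psi=\Psi_\infty^A+O(\e/\rho)$ outside $\{r<\e\}$.

\noindent
Moreover, $R$ and $g_c-g_\Phi$ are $O(\min(\rho,\e/\rho))$. In particular they are $O(\eta)$, and $\|R\|\leq C\e^{3/4}$.
\end{lemma}

\noindent{\it Proof.} Over $U$, define
$$\alpha_i=-n_iA+\Big({h_L\over2}+{\e\over2r}\Big)(n_j\,dn_k-n_k\,dn_j).$$
The terms containing $\e$ are the contraction of a flat K\"ahler form on $\C^2$ with the linear vector field $n\cdot\p_n$. So $\alpha_i$ is smooth on $C$, and $\alpha_i=O(\rho)$. Since $F_1={1\over2}r^{-3}\sum n_i\,dn_{jk}$, a direct calculation gives
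\begin{equation}\label{dalpha}
d\alpha_i=\o_i-n_iF_0+{1\over2}\,dh_L\wedge(n_j\,dn_k-n_k\,dn_j)=\o_i+O(\rho).
\end{equation}
Consequently the closed forms
$$\Phi_{in}=e^{123}+d\sum e^i\wedge\alpha_i,\qquad
\Psi_{in}={1\over6}\sum d\alpha_i\wedge d\alpha_i-d\sum e^{jk}\wedge\alpha_i$$
satisfy (a).

The same formulas with $\e=0$ define smooth closed forms $\Phi^0_{in},\Psi^0_{in}$ on $C_\infty$ near $\hat L$. By (\ref{dalpha}), for $r\geq\e$ we have $\Phi_{in}=(\Phi_{in}^0)^A+O(\e/\rho)$, and likewise for $\Psi_{in}$. By (\ref{normal}), $\Phi^0_{in}$ and $\Psi^0_{in}$ agree with $\Phi_\infty$ and $\Psi_\infty$ at the points of $\hat L$. Apply the relative Poincar\'e lemma along the horizontal lift of $n\cdot\p_n$. It gives invariant homogeneous forms $S,T$, vanishing to second order along $\hat L$, such that
$$\Phi_\infty-\Phi^0_{in}=dS,\qquad\Psi_\infty-\Psi_{in}^0=dT.$$
By (\ref{dtilde}), $d\tilde S=O(\rho)$, and $d\tilde S=(dS)^A+O(\e)$ for $r\geq\e$. The same holds for $T$. Hence $\Phi_{loc}=\Phi_{in}+d\tilde S$ and $\Psi_{loc}=\Psi_{in}+d\tilde T$ satisfy both (a) and (b) over $U$. Put
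$$\Phi={1\over3}\,d\iota_E\big(\chi\Phi_{loc}+(1-\chi)\Phi_\infty^A\big),\qquad
\Psi={1\over4}\,d\iota_E\big(\chi\Psi_{loc}+(1-\chi)\Psi_\infty^A\big).$$
These equal $\Phi_{loc}$ and $\Psi_{loc}$ near $L$. Elsewhere they are within $O(\e)$ of $\Phi^A_\infty$ and $\Psi^A_\infty$, by (\ref{dA}).

We have $\Theta(\Phi_\infty^A)=\Psi_\infty^A$, since $\Theta$ commutes with linear changes of coframe. So the positivity of $\Phi$ and the bound for $R$ follow from (a) where $\rho\leq\e^{1/2}$, and from (b) where $\rho\geq\e^{1/2}$. The same argument applies to $E^\flat-s\,ds$. Indeed, this form vanishes for the metric of $\Phi_\infty^A$. For the metric of $\Phi_{mod}$, it equals $s_L\,ds_L+2h\,n\cdot dn-s\,ds=O(\rho)$. Q.E.D.

\subsection{Moving the probe}

The closed $3$-form
$$\xi_\kappa=\kappa\wedge d(s^3)$$
has weight $3$. It will turn out to be an approximate solution of the linearized equation, and it is large near $L$. The next lemma allows us to trade it for a bounded form. Geometrically, this amounts to sliding the background past the brane.

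\begin{lemma}\label{lm:move}
We have $d\star_c\xi_\kappa=O(\e/\rho^2)$. There are closed forms $\xi_v=O(1)$ and $\Psi_v$ on $C$, of weights $3$ and $4$, such that
$$R_v:=\Theta'(\xi_v)-\Psi_v-\star_c\xi_\kappa=O(\e/\rho).$$
\end{lemma}

\noindent{\it Proof.} Put $H=-s_L^3$ and $G=\star_LdH$. By (\ref{kappa}) and Lemma \ref{lm:approx}, near $L$ we have
\begin{equation}\label{starkappa}
\star_c\xi_\kappa=\kappa\wedge G+O(\e/\rho).
\end{equation}
Since $\kappa$ is closed, the first statement follows.

Let $v$ be an invariant horizontal vector field on $C_\infty$, commuting with $E$ and supported where $\chi=1$. We require that along $L$ it equal $\sum v_i\p_{n_i}$, where $dH=-\sum v_ie^i$. By (\ref{GHred}) and (\ref{normal}),
$$\iota_v\o_0=dH+O(r),\qquad\iota_v\varphi_0=G+d\gamma+O(r),$$
where $\gamma={1\over2}h_L\sum v_i(n_j\,dn_k-n_k\,dn_j)$. Let $\chi'$ be a cut-off function like $\chi$, supported where $\chi=1$, and put
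$$S=\iota_v\Phi_\infty-d(\chi'H\theta_0),\qquad T=\iota_v\Psi_\infty-d(\chi'\theta_0\wedge\gamma).$$
Then $dS={\cal L}_v\Phi_\infty$ and $dT={\cal L}_v\Psi_\infty$. The coefficients of $\theta_0$ are $S_1=O(r)$ and $T_1=-G+O(r)$. Define $\xi_v=d\tilde S$ and $\Psi_v=d\tilde T$. By (\ref{dtilde}),
$$\xi_v=\widetilde{dS}+O(\e/\rho),\qquad\Psi_v=\widetilde{dT}-\kappa\wedge G+O(\e/\rho)$$
over $U$. In particular $\xi_v=O(1)$.

On $C_\infty$ we have $\Theta'(dS)=dT$, because $\Theta$ commutes with diffeomorphisms. By Lemma \ref{lm:approx}(b), it follows that $\Theta'(\widetilde{dS})-\widetilde{dT}=O(\e/\rho)$ for $r\geq\e$. For $r\leq\e$ this estimate only says that both terms are $O(1)$, which they are. Now use (\ref{starkappa}). Outside $U$, the forms $\xi_v$ and $\Psi_v$ vanish and $\xi_\kappa=O(\e)$. Q.E.D.

\section{The linearized equation}

We treat the two cases together. In Case II, the set $\hat L$ is empty, and everything involving $\kappa$, $\xi_v$, or the parameter $t$ below is to be omitted.

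\subsection{The kernel on the limit cone}

Let $\Sigma_\infty$ be the link of $C_\infty$, that is, $S^6$ or ${\bf CP}^3$. Let $\o_\Sigma$ be its fundamental $2$-form. We need one result from the deformation theory of nearly K\"ahler manifolds.

\medskip
\noindent{\bf Theorem} (Moroianu-Semmelmann \cite{MS}). {\it On the homogeneous nearly K\"ahler ${\bf CP}^3$, normalized to have scalar curvature $30$, every coclosed primitive $(1,1)$-form $a$ with $\Delta a=12a$ is zero.}

\medskip
Let $\cK$ be the finite-dimensional space of invariant $2$-forms $a$ on $\Sigma_\infty$ with $d^\dagger da=12a$. It contains $\o_\Sigma$. A {\it multiplier} is a triple $m=(\lambda,f,b)$, where $\lambda\in\R$, $f$ is a function of weight $0$, and $b$ is a $1$-form of weight $1$. It defines a $3$-form $u_m$ of weight $3$ by
$$\star_cu_m=f\Psi+2b\wedge\Phi+{\lambda\over4}\,\iota_E(d\log s\wedge\Psi).$$
This formula makes sense on both $C$ and $C_\infty$, and it gives
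\begin{equation}\label{um}
d\star_cu_m=d(f+\lambda\log s)\wedge\Psi+2\,db\wedge\Phi.
\end{equation}

\begin{lemma}\label{lm:kernel}
There is a vector space $\cM$ of multipliers on $C_\infty$, with $f$ and $b$ vanishing near $\hat L$, such that $(a,m)\mapsto\int\la a,\cD u_m\ra$ is a perfect pairing between $\cK$ and $\cM$.
\end{lemma}

\noindent{\it Proof.} Suppose that $a\in\cK$ pairs to zero with every such multiplier. We have to show that $a=0$.

By (\ref{D}), the form $\xi={1\over3}d(s^3a)$ is closed and coclosed. So $f_\xi$ and $b_\xi$ are harmonic. The function $f_\xi$ has weight $0$, so it is constant. Since $C_\infty$ is Ricci-flat, $|b_\xi|^2$ is subharmonic, and it also has weight $0$. Integrating over the link shows that $b_\xi$ is parallel. There is no nonzero parallel $1$-form on the Bryant-Salamon cone, and no invariant one on $\R^7$. Thus $b_\xi=0$.

For every $3$-form $u$ of weight $3$,
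$$\int\la a,\cD u\ra=\int\la da,u''\ra-4\la a,u'\ra=\int\la3\xi-7\,ds\wedge a,\,u\ra.$$
As $f$ and $b$ vary, $u_m$ runs over an $L^2$-dense set of invariant sections of $\Lambda^3_1\oplus\Lambda^3_7$. So these components of $3\xi-7\,ds\wedge a$ vanish. The $\Lambda^3_7$ component gives $\pi_7(ds\wedge a)=0$, which says that $a$ has type $(1,1)$. The $\Lambda^3_1$ component says that $\la a,\o_\Sigma\ra$ is constant. For $m=(1,0,0)$ we have $u_m={1\over4}s^2ds\wedge\o_\Sigma$, so this constant is $0$.

Thus $a$ is primitive of type $(1,1)$. It is coclosed because $12a=d^\dagger da$. In Case II, the theorem above gives $a=0$. In Case I, $\xi$ has harmonic coefficients of weight $0$, so it is a constant form on $\R^7$. It satisfies $\la\iota_\nu\xi,\iota_\nu\Phi_\infty\ra=\la a,\o_\Sigma\ra=0$ for every unit vector $\nu$, and hence lies in $\Lambda^3_7$. Since $b_\xi=0$, we get $\xi=0$. Q.E.D.

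\medskip
We move $\cM$ to $C$ by replacing $b$ with $b^A$ in Case I, and with $b^\e$ in Case II. Then $u_m=O(|m|)$. We also fix $\dim\cK$ invariant $2$-forms $\gamma_j$ on $\Sigma_\infty$, vanishing near $\hat L$, such that no nonzero element of $\cK$ is orthogonal to all of them. We move them to $\Sigma$ in the same way. A closed $3$-form $\xi$ of weight $3$ on $C$ is called {\it normalized} if
\begin{equation}\label{norm}
\int_\Sigma\la\xi',\gamma_j\ra=0\ \hbox{ for all }j,\qquad\int_{r\leq\e}\la\xi',\kappa\ra=0.
\end{equation}

\subsection{The kernel on the bubble}

\begin{lemma}\label{lm:TN}
Consider the Taub-NUT space with $A=\theta$ and $h=c+1/2r$, where $c>0$. Let $\beta$ be a circle-invariant form on it which is closed, coclosed, and tends to $0$ at infinity. Then $\beta$ is a constant multiple of $\kappa_\infty=d(A/h)$.
\end{lemma}

\noindent{\it Proof.} The metric is hyperk\"ahler. So the curvature term in the Bochner formula vanishes on all forms except anti-self-dual $2$-forms. The other components of $\beta$ have subharmonic norm, and vanish by the maximum principle.

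So $\beta$ is anti-self-dual. The form $\iota_V\beta$ is closed, hence equal to $d\psi$ for a smooth invariant function $\psi$ on $\C^2$. Then $\beta=A\wedge d\psi-h\star_3d\psi$. Using $dA=-\star_3dh$, we find that $d\beta=0$ means that $h\psi$ is harmonic on $\R^3\setminus0$. Now $h\psi=O(1/r)$ at the origin. At infinity $d\psi\to0$, so $h\psi=o(r)$. Therefore $h\psi$ is a linear combination of $1$ and $1/r$, and $d\psi$ is a multiple of $d(1/h)$. Q.E.D.

\subsection{The uniform estimate}

\begin{proposition}\label{pr:linear}
Let $\eta$ be small. For every $3$-form $u$ of weight $3$ and class $C^\alpha$ on $C$, there are unique $t\in\R$, $m\in\cM$, and a normalized closed $3$-form $\xi$ of weight $3$ and class $C^\alpha$, such that
\begin{equation}\label{linear}
d\star_c(\xi-t\xi_\kappa-u_m-u)=0.
\end{equation}
They satisfy $\|\xi\|+|t|+|m|\leq C\|u\|$.
\end{proposition}

\noindent{\it Proof.} It suffices to prove the estimate. To see this, consider $d^\dagger d-12$ as a map from $\{a\in L^2:da\in L^2\}$ to its dual, on invariant $2$-forms of the compact orbifold $\Sigma$. It equals $-12$ on closed forms and $\Delta-12$ on coexact forms, so it is Fredholm of index $0$. By (\ref{D}), the equations (\ref{norm}) and (\ref{linear}) are obtained from it by adding as many unknowns as constraints. Their weak solutions are of class $C^\alpha$, by Schauder theory for $d+d^\dagger$. So injectivity implies solvability.

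\medskip
\noindent$\bullet$ Step 1: The parameter $t$.

Write (\ref{linear}) as $\cD(\xi-t\xi_\kappa-u_m-u)=0$, and pair it with the closed form $\kappa$. Since $\xi_\kappa'=3\kappa$, we get
$$3t\int|\kappa|^2=\int\la\xi'-u_m'-u',\kappa\ra.$$
By (\ref{kappa}), $\int|\kappa|^2\geq c\,\e$ and $\int\rho^{-1/2}|\kappa|\leq C\e$. Hence
\begin{equation}\label{t}
|t|\leq C(\|\xi\|+|m|+\|u\|).
\end{equation}

Suppose now that the estimate fails. Then there is a sequence with $\eta\to0$, $\|\xi\|+|m|=1$, and $\|u\|\to0$. Along it $t$ is bounded, and Lemma \ref{lm:move} gives
\begin{equation}\label{small}
\rho^{3/2}\,|t\,d\star_c\xi_\kappa|\leq C\e^{1/2}\to0.
\end{equation}
The Schauder estimates in the standard charts then give
\begin{equation}\label{Schauder}
1\leq C\big(\sup\rho^{1/2}|\xi|+|m|\big)+o(1).
\end{equation}

\noindent$\bullet$ Step 2: The limit on $C_\infty$.

Along a subsequence, $m\to m_\infty$, and $\xi$ converges locally uniformly to an invariant form $\xi_\infty$ on $C_\infty\setminus\hat L$. It satisfies $d\xi_\infty=0$ and $d\star(\xi_\infty-u_{m_\infty})=0$. Since $|\xi_\infty|\leq Cr^{-1/2}$ and $\hat L$ has codimension $3$, these equations hold across $\hat L$ in the sense of distributions. So $\xi_\infty$ is smooth.

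Pairing $\cD\xi_\infty=\cD u_{m_\infty}$ with $\cK$ gives $m_\infty=0$, by (\ref{D}) and Lemma \ref{lm:kernel}. Then $\xi_\infty'\in\cK$, and (\ref{norm}) gives $\xi_\infty=0$. In Case II this already contradicts (\ref{Schauder}). In Case I, it shows that there are points with $s=1$ at which $\rho^{1/2}|\xi|\geq c>0$, and at which $\rho=\rho_*\to0$.

\medskip
\noindent$\bullet$ Step 3: The limits near $L$.

Multiply the metric by $\rho_*^{-2}$ around these points, and rescale $\xi$ so that its norm becomes $\rho_*^{1/2}|\xi|$. The terms $u$ and $u_m$ tend to $0$, and so does the term (\ref{small}). A subsequence converges to a nonzero closed and coclosed form $\xi_*$, whose norm is $O(\rho^{-1/2})$ in the rescaled variables. Rotations and dilations act transitively on $L$. Their generators, multiplied by $\rho_*$, converge to the translations along $L$, modulo the circle action. So $\xi_*$ is invariant under these translations and under the circle action.

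If $\rho_*/\e\to\infty$, the limit space is $\R^3\times(\R^3\setminus0)\times\R$ with a flat metric. The coefficients of $\xi_*$ are then harmonic functions on $\R^3\setminus0$ bounded by $Cr^{-1/2}$. They extend across the origin and decay, so they vanish. This is a contradiction.

Otherwise we may rescale by $\e$ instead, and the limit space is the product of $\R^3$ with a Taub-NUT space. Expand $\xi_*$ in the constant forms of $\R^3$. Each coefficient satisfies the hypotheses of Lemma \ref{lm:TN}. So $\xi_*=\kappa_\infty\wedge\upsilon$ for a constant $1$-form $\upsilon$ on $\R^3$. The isotropy group of a point of $L$ preserves $\xi_*$ and $\kappa_\infty$, and rotates $\R^3$ about the radial direction. So $\upsilon$ is a multiple of $ds$. By (\ref{kappa}), the rescaled $\kappa$ converges to a nonzero multiple of $\kappa_\infty$. The last condition in (\ref{norm}) therefore gives $\upsilon=0$, again a contradiction. Q.E.D.

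\section{Proof of Theorem \ref{th:cone}}

\subsection{The fixed point}

We look for a solution of the form $\bar\Phi=\Phi+\xi+t\xi_v$. Define a $3$-form $N=N(\xi,t)$ by
$$\star_cN=(1+f_\xi)R+(\star_c-\star)\xi+tR_v+Q(\xi+t\xi_v).$$
By (\ref{Theta}) and the definitions of $R$ and $R_v$,
\begin{equation}\label{expand}
\Theta(\bar\Phi)=\Psi+t\Psi_v+f_\xi\Psi+2b_\xi\wedge\Phi-\star_c(\xi-t\xi_\kappa-N).
\end{equation}
Consider the map which sends $(\xi,t)$ to the pair given by Proposition \ref{pr:linear} for $u=N(\xi,t)$.

In Case I, we have $\|N(0,0)\|\leq C\e^{3/4}$, $\|R_v\|\leq C\e^{1/2}$, and $\|\xi_v\|\leq C$. The unweighted H\"older norm is at most $C\e^{-1/2}\|\cdot\|$. So on a ball $\|\xi\|+|t|\leq C_1\e^{3/4}$, the Lipschitz constant of $N$ is at most
$$C(\e^{1/2}+C_1\e^{-1/2}\e^{3/4}).$$
In Case II, $\|N(0,0)\|\leq C\eta$, and the Lipschitz constant on a ball of radius $C_1\eta$ is at most $C(1+C_1)\eta$. In both cases, for $C_1$ large and $\eta$ small, the map is a contraction of this ball. We obtain $(\xi,t,m)$ with
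\begin{equation}\label{fixed}
d\star_c(\xi-t\xi_\kappa-u_m-N(\xi,t))=0.
\end{equation}
In Case I, it satisfies
\begin{equation}\label{size}
|\bar\Phi-\Phi|\leq C\e^{3/4}\rho^{-1/2}\leq C\e^{1/4}.
\end{equation}

The form $N$ depends on $\xi$ pointwise, with small derivative. So (\ref{fixed}) and $d\xi=0$ form an elliptic system, and $\xi$ is smooth by difference quotients and Schauder estimates. Thus $\bar\Phi$ is a smooth closed positive $3$-form of weight $3$. By (\ref{um}), (\ref{expand}), and (\ref{fixed}),
\begin{equation}\label{tau}
d\Theta(\bar\Phi)=\upsilon\wedge\Psi+2\beta\wedge\Phi,
\end{equation}
where, for $m=(\lambda,f,b)$, we have put
$$\upsilon=d(f_\xi-f-\lambda\log s),\qquad\beta=d(b_\xi-b).$$
These are closed forms, of weights $0$ and $1$. It remains to show that they vanish.

\subsection{A spectral gap}

\begin{lemma}\label{lm:gap}
For small $\eta$, every invariant $1$-form $\gamma$ on $\Sigma$ satisfies
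$$\int|d\gamma|^2+|d^\dagger\gamma|^2\geq{9\over2}\int|\gamma|^2.$$
\end{lemma}

\noindent{\it Proof.} We have $d\Theta(\Phi)=dR=O(\eta/\rho)$. So the Ricci curvature of $g_\Phi$ is $O(\eta/\rho^2)$. The same holds for $g_c$, because $g_c-g_\Phi=O(\eta)$. Hence $Ric(g_\Sigma)\geq(5-C\eta\rho^{-2})g_\Sigma$.

Next, every invariant Lipschitz function $F$ on $\Sigma$ satisfies
$$\int F^2/\rho^2\leq C\int|dF|^2+F^2.$$
Only the region near $L$ needs an argument. There the measure is comparable to $h\,dn_{123}$, while $h|dF|^2\geq c|\p_nF|^2$ and $h/\rho^2\leq C/r^2$. So the inequality follows from Hardy's inequality in $\R^3$.

We apply it to $F=|\gamma|$. By the Bochner formula,
$$\int|d\gamma|^2+|d^\dagger\gamma|^2\geq(1-C\eta)\int|\na\gamma|^2+(5-C\eta)\int|\gamma|^2.\qquad{\rm Q.E.D.}$$

Taking $\gamma$ exact, we see that the first nonzero eigenvalue on invariant functions is also at least $9/2$.

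\subsection{The vanishing of the torsion}

Let $\sigma=\sup(|\bar\Phi-\Phi|+|R|+|g_c-g_\Phi|)$, which tends to $0$ with $\eta$. We write $\approx$ for equality up to a term bounded pointwise by $C\sigma(|\upsilon|+|\beta|)$.

Since $\bar\Phi$ is closed, the Bianchi identity says that the $\Lambda^2_7$ component of $\star d\Theta(\bar\Phi)$ vanishes, where both $\star$ and the splitting are those of $\bar\Phi$. By (\ref{alg}) and (\ref{tau}), this gives
$$\star(\upsilon\wedge\star\Phi)+4\beta_7\approx0.$$
Using (\ref{alg}) again, in the form $\star\beta=3\star\!\beta_7-\beta\wedge\Phi$ and $\beta\wedge\star\Phi=\beta_7\wedge\star\Phi$, we obtain
$$\star_c\beta\approx-{3\over4}\,\upsilon\wedge\Psi-\beta\wedge\Phi,\qquad
\star_c\upsilon\approx-{4\over3}\,\beta\wedge\Psi.$$
Both right hand sides are closed. So there are homogeneous forms $X\approx0$ and $W\approx0$ with
$$d\star_c(\beta-X)=0,\qquad d\star_c(\upsilon-W)=0.$$

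In the rest of this subsection, $|\cdot|_2$ is the $L^2$ norm on $\Sigma$. Write $\beta=ds\wedge\gamma+s\,d\gamma$. By (\ref{cocl}),
$$d^\dagger d\gamma-4\gamma=d^\dagger X''-4X'.$$
Thus the closed part of $\gamma$ is that of $X'$. Pair the equation with the coexact part $\gamma_c$. By Lemma \ref{lm:gap},
$${1\over9}|d\gamma|_2^2\leq|d\gamma|_2^2-4|\gamma_c|_2^2\leq C|X|_2\,|d\gamma|_2.$$
Hence $|\beta|_2\leq C|X|_2$.

Similarly, write $\upsilon=dF+c\,ds/s$, where $c$ is a constant and $F$ has mean $0$ on $\Sigma$. By (\ref{cocl}),
$$d^\dagger dF-5c=d^\dagger W''-5W'.$$
Integrating gives $|c|\leq|W|_2$. Pairing with $F$ and using the spectral gap gives $|dF|_2\leq C|W|_2$.

Altogether, $|\upsilon|_2+|\beta|_2\leq C\sigma(|\upsilon|_2+|\beta|_2)$. For small $\eta$, this forces $\upsilon=0$ and $\beta=0$. So $\bar\Phi$ is torsion-free.

\subsection{The cone structure and the holonomy}

The metric $\bar g$ of $\bar\Phi$ is Ricci-flat and satisfies ${\cal L}_E\bar g=2\bar g$. We have to check that it is a Riemannian cone. This is the equality case of the Bishop-Gromov inequality.

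The metric $\bar g$ is comparable to $g_c$, so its completion adds a single point $o$. The distance $\varrho$ to $o$ is an invariant function of weight $1$. Applying Laplacian comparison from points close to $o$ on minimizing geodesics, we get ${\rm div}\,\na\varrho\leq6/\varrho$ in the sense of distributions. By homogeneity, the volume of $\{\varrho<T\}$ is a constant times $T^7$. By the coarea formula, the integral of ${\rm div}\,\na\varrho-6/\varrho$ against any test function of $\varrho$ is then $0$. So equality holds. It follows that $\varrho$ is smooth, and the Bochner formula gives $\na^2\varrho^2=2\bar g$.

Thus $\bar g$ is the cone over $\{\varrho=1\}$. This hypersurface meets each orbit of $E$ once and transversally, so it is equivariantly diffeomorphic to $\Sigma$. Since $\bar\Phi$ is parallel, it induces a nearly K\"ahler structure on it.

The orbifold $C$ is simply connected, as a quotient of $\C^4\setminus0$ by a connected group. So its holonomy group is one of $\{1\}$, $SU(2)$, $SU(3)$, $G_2$ \cite[\S 10.2]{J}. In the first three cases there is a parallel unit vector field $P$. The function $F=\bar g(P,\na\varrho)$ on the link then satisfies $\na^2F=-F\bar g$ and $F^2+|\na F|^2=1$. All its critical points are nondegenerate maxima or minima, so the link has the rational cohomology of a sphere. But $b_2(\W^3_{p,p,q,q})=1$. Hence the holonomy is $G_2$, and Theorem \ref{th:cone} is proved. Q.E.D.

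\section{The Type IIA solutions}

\subsection{The sources: proof of Theorem \ref{th:IIA}}

Let $V_1=V/p$, where $V$ is induced by $\p_z$. This is the generator of period $2\pi$ of the effective circle action on $C$. The action is free away from $z=0$ and $w=0$. The Hopf connections of $z$ and $w$ define a connection $p\theta_0+q\theta_1$ for it.

Apply Lemma \ref{lm:red} to $\bar\Phi$ and $V_1$. We obtain a symplectic form $\o$ and a closed, primitive, positive form $\varphi$ on the complement of the planes. They are invariant and homogeneous, and
$$\Lambda d(|\varphi|^2\hat\varphi)=-4\,d\bar A,\qquad\bar A=p\theta_0+q\theta_1+a,$$
where $a$ is a $1$-form on the complement of the planes.

The metric $\bar g$ is smooth in orbifold charts. So near $w=0$, the form $a$ has norm at most $C/|w|$ upstairs, and its derivative has norm at most $C/|w|^2$. In the coordinates $\mu(w)$, these bounds become $|a|\leq C/|\mu(w)|$ and $|da|\leq C/|\mu(w)|^2$. The same holds near $z=0$. The planes have codimension $3$, so $da$ is locally integrable and is the derivative of $a$ in the sense of currents. Therefore
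$$d(d\bar A)=p\,d(d\theta_0)+q\,d(d\theta_1)=2\pi(p\,\delta_{\Pi_0}+q\,\delta_{\Pi_1}),$$
which is (\ref{source}). Q.E.D.

\subsection{The limit: proof of Theorem \ref{th:probe}}

In Case I, the circle quotient of $C$ is $B$. The two stacks are $\{x=0\}$ and $L$, and $L$ is special Lagrangian by Lemma \ref{lm:probe}. On a compact set disjoint from $L$, Lemma \ref{lm:approx}(b) and (\ref{size}) give $|\bar\Phi-\Phi_\infty^A|\leq C\e^{3/4}$. The same bound holds for $\Theta(\bar\Phi)-\Psi_\infty^A$. Contracting with $V=pV_1$ gives the estimate for $p\,\o-\o_0$ and $p\,\varphi-\varphi_0$.

On $\{r\leq T\e\}$, for any fixed $T$, Lemma \ref{lm:approx}(a) and (\ref{size}) give $|\bar\Phi-\Phi_{mod}|\leq C_T\e^{1/4}$. After multiplication by $\e^{-2}$, the metric of $\Phi_{mod}$ converges in the orbifold charts around a point of $L$ to the product of $\R^3$ with the Taub-NUT metric for $h=h_L+1/2r$. Q.E.D.

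\end{document}
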